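\documentclass[a4paper,12pt,twoside]{article}
\usepackage{amsmath,amsfonts,amssymb,amsthm}
\usepackage[english]{babel}
\usepackage[T1]{fontenc}

\newtheorem{teo}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{prop}{Proposition}
\newtheorem{cor}{Corollary}
\theoremstyle{definition}
\newtheorem{example}{Example}

\newcommand{\re}{\mathbb{R}}
\newcommand{\ze}{\mathbb{Z}}
\newcommand{\er}{\mathbf{E}}
\newcommand{\pr}{\mathbf{P}}
\newcommand{\p}{\mathbb{P}}
\newcommand{\e}{\mathbb{E}}
\newcommand{\Q}{\mathbf{Q}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\Pib}{\overline{\Pi}}

\title{On the strong ratio limit property for renewal measures and increasing self-similar Markov processes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Caballero and Rivero described, on a logarithmic scale and under regular variation, an increasing self-similar Markov process whose Lamperti subordinator has infinite mean. Here we determine, for every non-arithmetic subordinator, whether the limit theorem of Bertoin and Caballero holds on the natural scale after renormalisation. The main step is a ratio form of Blackwell's renewal theorem that needs no moments and no regularity: the renewal measure is asymptotically proportional to Lebesgue measure if and only if reaching a distant interval in one jump has negligible probability compared with reaching it at all. In particular, an aperiodic recurrent renewal sequence satisfies $u_{n+1}/u_n\to1$ if and only if $f_n/u_n\to0$. This characterises the recurrent Markov chains that have the strong ratio limit property. The same argument shows that, for a transient random walk on a countable abelian group with step law $\mu$ and Green function $G$, all points of the Martin boundary are harmonic if and only if $\mu(x)/G(x)\to0$.
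\end{abstract}

\section{Introduction}

Fix $\alpha>0$ and let $X=\{X(t),t\geq0\}$ be a positive self-similar Markov process of index $1/\alpha$ with increasing paths. We write $\p_x$ for its law when it starts from $x>0$. By Lamperti's transformation \cite{lamperti}, there is a subordinator $(\xi,\pr)$ such that $\p_x$ is the law of
$$x\exp\{\xi_{\tau(tx^{-\alpha})}\},\quad t\geq0,\qquad\text{where $\tau$ is the inverse of }\ s\mapsto\int_0^se^{\alpha\xi_r}\dd r.$$
We denote by $\phi$ the Laplace exponent of $\xi$, by $\Pi$ its L\'evy measure, and we put $\Pib(x)=\Pi(]x,\infty[)$. The potential measure and the exponential functional of $\xi$ are
$$U(\dd x)=\int_0^\infty\pr(\xi_s\in\dd x)\,\dd s,\qquad I=\int_0^\infty e^{-\alpha\xi_s}\dd s.$$
Throughout, $\xi$ is not killed and is non-arithmetic.

Bertoin and Caballero \cite{BC} proved that if $m=\er(\xi_1)$ is finite, then
\begin{equation}\label{eq:BC}
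\lim_{x\to0+}\e_x\left(f(X(t))\right)=\frac1{\alpha m}\,\er\left(\frac1I\,f\left((t/I)^{1/\alpha}\right)\right),\qquad t>0,
\end{equation}
for bounded continuous $f$. By scaling, this says that $t^{-1/\alpha}X(t)$ has a proper limit law as $t\to\infty$. If $m=\infty$, then $t^{-1/\alpha}X(t)$ tends to infinity in probability. That case was studied by Caballero and Rivero \cite{CR}, who showed that $\log X(t)/\log t$ converges in law exactly when $\phi$ is regularly varying at $0$. They also pointed out that a $\sigma$-finite substitute for the law of the process started from $0$ still exists. Indeed, the right-hand side of \eqref{eq:BC} makes sense once the factor $1/m$ is removed. It is then natural to ask when this $\sigma$-finite law is the limit of the laws $\p_x$, suitably normalised.

The factor $1/m$ is the limit of $U(]x,x+1])$ in Blackwell's renewal theorem. When $m=\infty$ that theorem only says that $U(]x,x+1])\to0$. What we need to know is whether $U$ is still asymptotically \emph{proportional} to Lebesgue measure.

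This is an old question. For a renewal sequence $(u_n)$, generated by an aperiodic probability $(f_n)$ on the positive integers, it asks whether $u_{n+1}/u_n\to1$. In that form it was studied by de Bruijn and Erd\H{o}s \cite{dBE}, and Orey \cite{orey} showed that it governs the strong ratio limit property of recurrent Markov chains. The answer can be negative, as an example of Dyson shows, see \cite{chung}. Several sufficient conditions are classical. Among them are the condition $\limsup f_{n+1}/f_n\leq1$ of Garsia, Orey and Rodemich \cite{GOR}, reversibility of the chain \cite{orey}, and the uniform aperiodicity condition of Kingman and Orey \cite{KO}. The necessary and sufficient conditions that we know of from this literature, such as $\limsup u_{n+1}/u_n\leq1$, again ask for a comparison between different terms of $(u_n)$.

A second line of work assumes that the tail of the step law is regularly varying with index $-\beta$, $0<\beta\leq1$, and looks for an explicit equivalent of the renewal measure. This is the strong renewal theorem of Garsia and Lamperti \cite{GL} and Erickson \cite{erickson}. It always holds when $\beta>1/2$ and can fail for smaller $\beta$ \cite{williamson}. Doney \cite{doney} gave a sufficient condition, and Caravenna and Doney \cite{CD} found the exact one. Under other structural hypotheses, the index $0$ is treated in \cite{AB} and the semistable case in \cite{KT}.

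Our first main result answers the question for every step distribution.

\begin{teo}\label{th:1}
Let $\mu$ be a probability measure on $[0,\infty[$ with $\mu(\{0\})<1$, and let $V=\sum_{n\geq0}\mu^{*n}$. If $\mu$ is non-arithmetic, let $\ell$ be Lebesgue measure. If $\mu$ is arithmetic, assume that its span is $1$, let $\ell$ be counting measure on $\ze$, and let $x$ run through the integers. The following assertions are equivalent, as $x\to\infty$:
\begin{itemize}
\item[(i)] $\mu(]x,x+1])=o\left(V(]x,x+1])\right)$.
\item[(i')] For some $A>0$, $\ \mu(]x,x+1])=o\left(V(]x-A,x+A])\right)$.
\item[(ii)] For every bounded interval $J$,
$$\frac{V(x+J)}{V(]x,x+1])}\longrightarrow\ell(J).$$
\end{itemize}
\end{teo}

We call (i) the \emph{one-jump condition}. Its necessity is elementary, and we do not claim it as new. The content of the theorem is its sufficiency, which to our knowledge was not known even for renewal sequences. Observe that checking (i) or (i') requires only a \emph{lower} bound on $V$. Such a bound is obtained by exhibiting some ways of reaching $x$, whereas the difficult part of the renewal theorems quoted above is the upper bound.

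Consider now an irreducible, aperiodic and recurrent Markov chain on a countable set, with $n$-step transition probabilities $p_n(i,j)$ and invariant measure $\pi$. It has the \emph{strong ratio limit property} if
$$\frac{p_{n+r}(i,j)}{p_n(i',j')}\xrightarrow[n\to\infty]{}\frac{\pi(j)}{\pi(j')}\qquad\text{for all states }i,j,i',j'\text{ and all }r\in\ze.$$
By Orey's theorem \cite{orey}, this holds if and only if $p_{n+1}(0,0)/p_n(0,0)\to1$ for one state $0$. So Theorem \ref{th:1} gives at once the following characterisation.

\begin{cor}\label{cor:orey}
Fix a state $0$. Let $u_n=p_n(0,0)$, and let $f_n$ be the probability that the first return to $0$ occurs at time $n$. Then the chain has the strong ratio limit property if and only if $f_n/u_n\to0$.
\end{cor}

We return to the process $X$. Put
$$u(x)=U(]x,x+1]),\qquad a(t)=\e_1\left(X(t)^{-\alpha}\right).$$
Let $\nu_t$ be the law of $tX(t)^{-\alpha}$ under $\p_1$ biased by $X(t)^{-\alpha}$, that is,
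$$\nu_t(f)=\frac1{a(t)}\,\e_1\left(X(t)^{-\alpha}f\left(tX(t)^{-\alpha}\right)\right),\qquad t>0.$$
The bias discounts the paths that have escaped far beyond the scale $t^{1/\alpha}$. When $m<\infty$, \eqref{eq:BC} corresponds to the convergence of $\nu_t$ to the law of $I$.

\begin{teo}\label{th:2}
The following assertions are equivalent:
\begin{itemize}
\item[(i)] $\Pi(]x,x+1])=o(u(x))$ as $x\to\infty$.
\item[(i')] For some $A>0$, $\ \Pi(]x,x+1])=o\left(U(]x-A,x+A])\right)$ as $x\to\infty$.
\item[(ii)] For every bounded interval $J$, the ratio $U(x+J)/u(x)$ tends to the length of $J$ as $x\to\infty$.
\item[(iii)] As $t\to\infty$, $\nu_t$ converges weakly to a probability measure on $[0,\infty[$.
\item[(iv)] The function $a$ is regularly varying at infinity.
\end{itemize}
In this case the limit in (iii) is the law of $I$, and $a(t)\sim u(\alpha^{-1}\log t)/(\alpha t)$. Moreover, for every $t>0$ and every bounded continuous function $f$ on $]0,\infty[$ that vanishes near infinity,
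\begin{equation}\label{eq:entrance}
\lim_{x\to0+}\frac{\e_x\left(f(X(t))\right)}{u(\log(1/x))}=\frac1\alpha\,\er\left(\frac1I\,f\left((t/I)^{1/\alpha}\right)\right).
\end{equation}
\end{teo}

If $m<\infty$, then (i) is automatic and \eqref{eq:entrance} reduces to \eqref{eq:BC}. If $m=\infty$, then \eqref{eq:entrance} gives both the rate at which $t^{-1/\alpha}X(t)$ leaves bounded sets and the shape of what remains. We will see in Section \ref{sect:examples} that (i) holds for every L\'evy measure with an eventually decreasing density, however irregular its tail. On the other hand, (i) can fail when $\phi$ is regularly varying. Thus neither the condition of \cite{CR} nor the one-jump condition implies the other.

Theorem \ref{th:2} bears on two further topics of \cite{CR}. The first is the random variable $R$ of Bertoin and Yor \cite{BY}, which is characterised by $a(t)=\er(e^{-tR})$. Corollary 1 of \cite{CR} gives a $o(\cdot)$ bound for its left tail. Karamata's Tauberian theorem (Theorem 1.7.1' in \cite{BGT}) turns Theorem \ref{th:2} into an exact statement.

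\begin{cor}\label{cor:R}
The function $s\mapsto\pr(R\leq s)$ is regularly varying at $0$ if and only if (i) in Theorem \ref{th:2} holds. In that case
$$\pr(R\leq s)\sim\frac s\alpha\,u\left(\alpha^{-1}\log(1/s)\right),\qquad s\to0+.$$
\end{cor}

The second is fragmentation. Let $Y=(Y_1,Y_2,\ldots)$ be a conservative self-similar fragmentation of index $\alpha>0$, without erosion, started from a unit mass. The reciprocal of its tagged fragment is an increasing self-similar Markov process $X$, and $\e\left(\sum_iY_i(t)f(Y_i(t))\right)=\e_1\left(f(1/X(t))\right)$, see \cite{bertoin}. We assume that the associated subordinator is non-arithmetic. The ratio in the next statement is then $\nu_t(f)$. So the self-similar profile found in \cite{bertoin} for finite mean persists, on average, exactly under the one-jump condition.

\begin{cor}\label{cor:frag}
The ratio
$$\frac{\e\left(\sum_iY_i(t)^{1+\alpha}f(tY_i(t)^\alpha)\right)}{\e\left(\sum_iY_i(t)^{1+\alpha}\right)}$$
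converges to $\er(f(I))$ as $t\to\infty$, for every bounded continuous $f$, if and only if (i) in Theorem \ref{th:2} holds.
\end{cor}

The argument behind Theorem \ref{th:1} uses commutativity but not the order of the real line. It therefore applies to random walks in any dimension. Let $\Gamma$ be a countably infinite abelian group, and let $\mu$ be a measure on $\Gamma$ of mass at most $1$ whose support generates $\Gamma$ as a semigroup. Assume that the Green function $G(x)=\sum_{n\geq0}\mu^{*n}(x)$ is finite. We write $x\to\infty$ when $x$ leaves every finite set. The points of the Martin boundary are the pointwise limits of the functions $y\mapsto G(x-y)/G(x)$ along sequences $x\to\infty$. They are always superharmonic. For walks with unbounded steps they need not be \emph{harmonic}, that is, they need not solve $H(y)=\sum_z\mu(z)H(y+z)$. The classical descriptions of this boundary rely on moment assumptions, see \cite{NS,spitzer,woess}.

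\begin{teo}\label{th:3}
Every point of the Martin boundary is harmonic if and only if $\mu(x)/G(x)\to0$ as $x\to\infty$. In particular, suppose that $\mu$ is a symmetric probability, or a probability on $\ze^d$ with mean zero. Then
\begin{equation}\label{eq:onepoint}
\lim_{x\to\infty}\frac{G(x+y)}{G(x)}=1\quad\text{for all }y\in\Gamma
\end{equation}
if and only if $\mu(x)/G(x)\to0$.
\end{teo}

\begin{cor}\label{cor:Zd}
Consider an irreducible random walk on $\ze^d$, $d\geq3$, with mean zero and finite variance. If $\mu(x)=o(|x|^{2-d})$, then \eqref{eq:onepoint} holds. In dimensions $3$ and $4$ it always holds.
\end{cor}

For $d=3$ this is classical \cite{spitzer}. For $d\geq4$, the Newtonian asymptotics of $G$, from which \eqref{eq:onepoint} is usually deduced, require more than a second moment \cite{uchiyama}.

All three theorems come from one inequality. It says that if long steps are rare, and a single long step is an unlikely way of covering its own length, then the first step of a path to $x$ is unlikely to be long, uniformly in $x$.

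\begin{prop}\label{prop:1}
Let $\mu$ be a measure of mass at most $1$ on a group $\Gamma$, let $V=\sum_{n\geq0}\mu^{*n}$, and let $\varepsilon>0$. Consider either of the following settings.
\begin{itemize}
\item[(D)] $\Gamma$ is countable and abelian, and $D\subset\Gamma$ is such that $\mu(\{z\})\leq\varepsilon V(\{z\})$ for all $z\in D$. Put $k=1_{\{0\}}$ and $c=1$.
\item[(C)] $\Gamma=\re$ and $D=\,]K,\infty[$ with $K\in\ze$. For some integer $A\geq1$ and all integers $n\geq K$,
$$\mu(]n,n+1])\leq\varepsilon V(]n-A,n+A]).$$
Put $k(x)=e^{-|x|}$ and $c=e^{A+1}$.
\end{itemize}
Assume that $g(x)=\int k(x-y)V(\dd y)$ is finite. If $0<\eta\leq1$ and $\mu(D)\leq\eta/4$, then
\begin{equation}\label{eq:key}
\int_Dg(x-z)\,\mu(\dd z)\leq\left(2\eta+\frac{900\,c^3\varepsilon}{\eta^5}\right)g(x)\qquad\text{for all }x\in\Gamma.
\end{equation}
\end{prop}

The idea is to replace the first step of a path, when it is long, by a whole path with the same displacement. This multiplies its weight by at least $1/\varepsilon$. The obstacle is that a path obtained in this way has many preimages, one for each initial segment. We remove it by replacing only a step that is smaller than the two steps following it, in an order defined by $g$ itself. Since the steps are exchangeable, the expected number of preimages is then bounded, for the same reason that an exchangeable sequence has few pairs of consecutive records. The use of symmetry between the steps is familiar from the Hewitt--Savage proof of the Choquet--Deny theorem. The passage from \eqref{eq:key} to a ratio limit, through compactness and harmonic functions, is standard.

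Sections \ref{sect:prop} to \ref{sect:th3} contain the proofs, one result per section. Section \ref{sect:examples} gives explicit criteria for the one-jump condition and an example where it fails. The last section compares our results with the strong renewal theorem and answers a question of \cite{CR} on almost sure convergence.

\section{Proof of Proposition \ref{prop:1}}\label{sect:prop}

We have $g=k+\mu*g$, so \eqref{eq:key} is trivial if $g(x)=0$. Fix $x$ with $g(x)>0$, and put
$$\psi(z)=g(x-z),\qquad z\in\Gamma.$$
Let $\Q$ be the law of a finite random sequence $(Z_1,\ldots,Z_N)$, $N\geq0$, given by
$$\Q(N=n,\,Z_1\in\dd z_1,\ldots,Z_n\in\dd z_n)=\frac{k(x-z_1-\cdots-z_n)}{g(x)}\,\mu(\dd z_1)\cdots\mu(\dd z_n).$$
It is a probability measure, and given $N$ the steps are exchangeable. Write $S_i=Z_1+\cdots+Z_i$. Integrating out the steps after the $i$-th gives
\begin{equation}\label{eq:marginal}
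\Q(N\geq i,\,Z_1\in\dd z_1,\ldots,Z_i\in\dd z_i)=\frac{\psi(z_1+\cdots+z_i)}{g(x)}\,\mu(\dd z_1)\cdots\mu(\dd z_i).
\end{equation}
In particular, \eqref{eq:key} is a bound for $\Q(N\geq1,Z_1\in D)$.

Call $y,z\in\Gamma$ \emph{close} if $y=z$ in setting (D), and if $|y-z|\leq A+1$ in setting (C). For close $y,z$ and any $w\in\Gamma$ we have
\begin{equation}\label{eq:lip}
k(w-z)\leq c\,k(w-y),\qquad\psi(y)\leq c\,\psi(z).
\end{equation}
We use the hypothesis on $D$ in the following form. If $f,\tilde f\geq0$ are measurable and $f(z)\leq\tilde f(y)$ whenever $y$ and $z$ are close, then
\begin{equation}\label{eq:dom}
\int_Df\,\dd\mu\leq c\,\varepsilon\int\tilde f\,\dd V.
\end{equation}
This is clear in setting (D). In setting (C), for $n\geq K$,
$$\int_{]n,n+1]}f\,\dd\mu\leq\varepsilon V(]n-A,n+A])\sup_{]n,n+1]}f\leq\varepsilon\int_{]n-A,n+A]}\tilde f\,\dd V,$$
and each point lies in at most $2A\leq c$ of the intervals $]n-A,n+A]$.

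Say that a sequence $\omega=(z_1,\ldots,z_n)$ is \emph{dense} if $n\geq2$ and at least $\eta n$ of its terms belong to $D$. For $\lambda\geq1$ and $z\in\Gamma$, put
$$F_\lambda(z,\omega)=\begin{cases}1&\text{if $\omega$ is dense and }\psi(z)\leq\lambda\min\{\psi(z_1),\psi(z_2)\},\\0&\text{otherwise.}\end{cases}$$
Finally, define the events
\begin{align*}
E&=\left\{N\geq3,\ Z_1\in D,\ F_1\left(Z_1,(Z_2,\ldots,Z_N)\right)=1\right\},\\
E_i&=\left\{N\geq i+2,\ F_c\left(S_i,(Z_{i+1},\ldots,Z_N)\right)=1\right\},\qquad i\geq0.
\end{align*}
Our first lemma carries out the replacement of a step by a path.

\begin{lemma}\label{lemma:replace}
We have $\Q(N=n,Z_1\in D)\leq c^2\varepsilon$ for every $n\geq1$, and
$$\Q(E)\leq c^2\varepsilon\sum_{i\geq0}\Q(E_i).$$
\end{lemma}

\begin{proof}
By \eqref{eq:lip} and \eqref{eq:dom}, $\int_Dk(w-z)\mu(\dd z)\leq c^2\varepsilon g(w)$ for every $w$. Hence, by exchangeability and \eqref{eq:marginal},
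$$\Q(N=n,Z_1\in D)=\Q(N=n,Z_n\in D)\leq c^2\varepsilon\,\Q(N\geq n-1)\leq c^2\varepsilon.$$

For the second bound, let $M=\sum_n\mu^{\otimes n}$, a measure on finite sequences, and let $s(\omega)$ be the sum of the terms of $\omega$. If $y$ and $z$ are close, \eqref{eq:lip} gives
$$F_1(z,\omega)\,k(x-z-s(\omega))\leq c\,F_c(y,\omega)\,k(x-y-s(\omega)).$$
So \eqref{eq:dom} yields
\begin{align*}
g(x)\,\Q(E)&=\int M(\dd\omega)\int_D\mu(\dd z)\,F_1(z,\omega)\,k(x-z-s(\omega))\\
&\leq c^2\varepsilon\sum_{i\geq0}\int M(\dd\omega)\int\mu^{*i}(\dd y)\,F_c(y,\omega)\,k(x-y-s(\omega)).
\end{align*}
The term of index $i$ in the last sum equals $g(x)\Q(E_i)$.
\end{proof}

The second lemma bounds the expected number of preimages. It is essential that the bound does not depend on $x$ or on the length of the path.

\begin{lemma}\label{lemma:count}
We have $\sum_{i\geq0}\Q(E_i)\leq288\,c/\eta^2$.
\end{lemma}

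\begin{proof}
On $\{N\geq i\}$, let $B_i$ be the number of indices $r\leq i$ with $Z_r\in D$. For $i\geq1$ we cover $E_i$ by three events:
\begin{align*}
E_i'&=\left\{N\geq i+2,\ B_i<\eta i/2,\ B_N-B_i\geq\eta(N-i)\right\},\\
E_i''&=\Big\{N\geq i,\ B_i\geq\eta i/2,\ \psi(S_i)\leq c\max_{r\leq i}\psi(Z_r)\Big\},\\
E_i'''&=\Big\{N\geq i+2,\ \max_{r\leq i}\psi(Z_r)<\min\{\psi(Z_{i+1}),\psi(Z_{i+2})\}\Big\}.
\end{align*}
Indeed, on $E_i\setminus(E_i'\cup E_i'')$ we have
$$c\max_{r\leq i}\psi(Z_r)<\psi(S_i)\leq c\min\{\psi(Z_{i+1}),\psi(Z_{i+2})\}.$$

\emph{The events $E_i'$.} Condition on $N=n$ and $B_N=b$. The positions of the steps in $D$ then form a uniformly chosen subset of $\{1,\ldots,n\}$ of size $b$. On $E_i'$, the proportions of such steps in the blocks $\{1,\ldots,i\}$ and $\{i+1,\ldots,n\}$ differ by more than $\eta/2$. So the proportion in the shorter block, whose length is $j=\min\{i,n-i\}$, differs from $b/n$ by more than $\eta/4$. By Hoeffding's inequality for sampling without replacement \cite{hoeffding}, this has probability at most $2\exp(-j\eta^2/8)$. Each $j\geq1$ arises from at most two values of $i$. Therefore
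$$\sum_{i\geq1}\Q(E_i')\leq4\sum_{j\geq1}e^{-j\eta^2/8}\leq\frac{32}{\eta^2}.$$

\emph{The events $E_i''$.} The measure \eqref{eq:marginal} is symmetric, so
$$\Q(E_i'')\leq i\,\Q\left(N\geq i,\ B_i\geq\eta i/2,\ \psi(S_i)\leq c\,\psi(Z_1)\right).$$
On the last event, the density in \eqref{eq:marginal} is at most $c\psi(z_1)/g(x)$. Also, the number $b'$ of terms of $(z_2,\ldots,z_i)$ in $D$ satisfies $(3/2)^{b'+1-\eta i/2}\geq1$. Now $\int\psi\,\dd\mu\leq g(x)$, and the integral of $(3/2)^{b'}$ against $\mu^{\otimes(i-1)}$ is at most $(1+\mu(D)/2)^{i-1}\leq e^{\eta i/8}$. Since $\frac12\log\frac32-\frac18>\frac1{13}$, we obtain
$$\Q(E_i'')\leq\tfrac32\,c\,i\,e^{-\eta i/13}.$$
Using $\sum_{i\geq1}ie^{-is}\leq s^{-2}$ for $s>0$, we get $\sum_{i\geq1}\Q(E_i'')\leq254\,c/\eta^2$.

\emph{The events $E_i'''$.} Among the numbers $\psi(Z_1),\ldots,\psi(Z_{i+2})$, at most one pair can strictly exceed all the others. By symmetry, $\Q(E_i''')\leq\binom{i+2}2^{-1}$, and these bounds sum to $1$ over $i\geq1$.

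Adding the three estimates and $\Q(E_0)\leq1$ gives the result.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:1}]
Let $\mathcal A=\{N\geq2/\eta,\ B_N\geq2\eta N\}$. On $\mathcal A$ we have $N\geq4$ and $B_N-2\geq\eta N$. In particular $(Z_2,\ldots,Z_N)$ is dense. So $E$ contains the event
$$\mathcal A\cap\{Z_1,Z_2,Z_3\in D\}\cap\left\{\psi(Z_1)\leq\min\{\psi(Z_2),\psi(Z_3)\}\right\}.$$
On $\mathcal A$, the conditional probability of $\{Z_1,Z_2,Z_3\in D\}$ given $N$ and $B_N$ is at least $((B_N-2)/N)^3\geq\eta^3$. By symmetry in the first three steps, we deduce that $\Q(E)\geq\eta^3\Q(\mathcal A)/3$. Lemmas \ref{lemma:replace} and \ref{lemma:count} now give
$$\Q(\mathcal A)\leq\frac{864\,c^3\varepsilon}{\eta^5}.$$
Given $N\geq1$ and $B_N$, the probability that $Z_1\in D$ is $B_N/N$. Treating the paths with $N<2/\eta$ by the first part of Lemma \ref{lemma:replace}, we conclude that
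$$\Q(N\geq1,Z_1\in D)\leq\frac{2c^2\varepsilon}\eta+2\eta+\Q(\mathcal A)\leq2\eta+\frac{900\,c^3\varepsilon}{\eta^5}.$$
By \eqref{eq:marginal}, this is \eqref{eq:key}.
\end{proof}

\section{Proof of Theorem \ref{th:1}}\label{sect:th1}

We will use the following theorem of Deny \cite{deny}. Let $\Gamma$ be $\re$ or a countable abelian group, and let $\mu$ be a probability on $\Gamma$ whose support generates a dense subgroup. Then every positive continuous solution of $H(y)=\int H(y+z)\mu(\dd z)$ is a mixture of exponentials $\chi$ with $\int\chi\,\dd\mu=1$. Here an exponential is a continuous homomorphism from $\Gamma$ to the multiplicative group $]0,\infty[$.

It is clear that (i) implies (i'). Assume (i'), where we may take $A$ to be an integer. Let $k(x)=e^{-|x|}$ and $g=V*k$. Since $\sup_xV(]x,x+1])<\infty$, the function $g$ is finite. It is positive and satisfies
\begin{equation}\label{eq:g}
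g=k+\mu*g,\qquad g(x+y)\leq e^{|y|}g(x).
\end{equation}
For $x\geq L$ we have $g(x)\geq V([0,L])k(x)$. As $V$ has infinite mass, it follows that $k(x)/g(x)\to0$ as $x\to\infty$.

Let $\delta\in\,]0,1[$. Apply Proposition \ref{prop:1} in setting (C) with $\eta=\delta/4$, and with $\varepsilon$ so small that $900c^3\varepsilon\eta^{-5}\leq\delta/2$. By (i'), its hypotheses hold for every sufficiently large integer $K$. For such $K$,
\begin{equation}\label{eq:tight}
\int_{]K,\infty[}g(x-z)\,\mu(\dd z)\leq\delta\,g(x)\qquad\text{for all }x\in\re.
\end{equation}

Take any sequence $x_n\to\infty$. By \eqref{eq:g} and the Arzel\`a--Ascoli theorem, along a subsequence the functions $y\mapsto g(x_n-y)/g(x_n)$ converge locally uniformly to a positive continuous function $H$ with $H(0)=1$. Evaluate \eqref{eq:g} and \eqref{eq:tight} at $x_n-y$, divide by $g(x_n)$ and let $n\to\infty$. This gives
$$(1-\delta)H(y)\leq\int_{[0,K]}H(y+z)\,\mu(\dd z)\leq H(y),\qquad y\in\re.$$
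Letting $K\to\infty$ and then $\delta\to0$, we find that $H(y)=\int H(y+z)\mu(\dd z)$.

Let $\Gamma=\re$ in the non-arithmetic case and $\Gamma=\ze$ in the arithmetic case. Since $\mu$ is a probability on $[0,\infty[$ that is not concentrated at $0$, the equation $\int e^{\theta z}\mu(\dd z)=1$ has the single solution $\theta=0$. By Deny's theorem, $H=1$ on $\Gamma$. The sequence $(x_n)$ was arbitrary, so
\begin{equation}\label{eq:long}
\frac{g(x+y)}{g(x)}\xrightarrow[x\to\infty]{}1,\qquad\text{locally uniformly in }y\in\Gamma.
\end{equation}

It remains to remove the kernel $k$. Suppose first that $\mu$ is non-arithmetic, and let $f$ be of class $C^2$ with compact support. Then $(f-f'')*k=2f$, and so
$$\frac1{g(x)}\int f(z-x)\,V(\dd z)=\frac12\int(f-f'')(y)\,\frac{g(x+y)}{g(x)}\,\dd y\xrightarrow[x\to\infty]{}\frac12\int f(y)\,\dd y.$$
Thus $V(x+\dd y)/g(x)$ converges vaguely to half of Lebesgue measure, which implies (ii). In the arithmetic case we have
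$$(e-e^{-1})\,V(\{n\})=(e+e^{-1})\,g(n)-g(n-1)-g(n+1),\qquad n\in\ze.$$
By \eqref{eq:long}, $V(\{n\})/g(n)$ has a positive limit, and (ii) follows again.

Finally, assume (ii). Since $V=\delta_0+\mu*V$ and $V(\{0\})\geq1$, for $x>K>0$ we have
$$V(]x,x+1])\geq\int_{[0,K]}V(]x-z,x-z+1])\,\mu(\dd z)+\mu(]x,x+1]).$$
By Fatou's lemma, $\limsup_{x\to\infty}\mu(]x,x+1])/V(]x,x+1])\leq\mu(]K,\infty[)$. Letting $K\to\infty$ gives (i). \qed

\section{Proof of Theorem \ref{th:2}}\label{sect:th2}

In this section $\mu$ is the law of $\xi_{\mathbf e}$, where $\mathbf e$ is an independent exponential time of parameter $1$. It is non-arithmetic, and
\begin{equation}\label{eq:embed}
U=\sum_{n\geq1}\mu^{*n}=\mu+\mu*U.
\end{equation}
Consider the event that exactly one jump larger than $1$ occurs before $\mathbf e$, and that the rest of $\xi_{\mathbf e}$ is at most $1$. It shows that there is a constant $c_0>0$ such that
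\begin{equation}\label{eq:muPi}
\mu(]x,x+2])\geq c_0\,\Pi(]x,x+1]),\qquad x\geq1.
\end{equation}
We first transfer Theorem \ref{th:1} to subordinators.

\begin{lemma}\label{lemma:sub}
The assertions (i), (i') and (ii) of Theorem \ref{th:2} are equivalent.
\end{lemma}

\begin{proof}
If (ii) holds, then $\mu(]x,x+1])=o(u(x))$ by Theorem \ref{th:1}, and (i) follows from \eqref{eq:muPi}. Clearly (i) implies (i'). Assume (i'). Fix a point $b>0$ in the support of $\mu$, enlarge $A$ so that $A\geq b$, and put $J=\,]-A,A]$. By Theorem \ref{th:1} and \eqref{eq:embed}, it is enough to show that $\mu(]x,x+1])=o(U(x+J))$.

We claim that
\begin{equation}\label{eq:subexp}
e^{\theta x}U(x+J)\xrightarrow[x\to\infty]{}\infty\qquad\text{for every }\theta>0.
\end{equation}
Since $\int e^{\theta z/2}\mu(\dd z)>1$, there are $L>b$ and $\theta'\in[0,\theta/2]$ such that $e^{\theta'z}1_{\{z\leq L\}}\mu(\dd z)$ is a probability. It has finite mean, and it is either non-arithmetic or arithmetic with span at most $b$. By the classical renewal theorem, its renewal measure $V'$ satisfies $\liminf_{x\to\infty}V'(x+J)>0$. For $x>A$ we have $U(x+J)\geq e^{-\theta'(x+A)}V'(x+J)$, and the claim follows.

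Given $\varepsilon>0$, choose $K$ such that $\Pi(]y,y+1])\leq\varepsilon U(y+J)$ for $y\geq K$. Let $\Pi_K$ be the restriction of $\Pi$ to $]K+1,\infty[$. Then $\Pi_K(]y,y+1])\leq\varepsilon U(y+J)$ for every $y\in\re$. By the compensation formula,
\begin{align*}
&\pr\left(\xi_{\mathbf e}\in\,]x,x+1],\ \xi\text{ has a jump larger than $K+1$ before }\mathbf e\right)\\
&\qquad\leq\int_0^\infty se^{-s}\,\er\left(\Pi_K(]x-\xi_s,x-\xi_s+1])\right)\dd s\\
&\qquad\leq\varepsilon\,(\mu^{*2}*U)(x+J)\leq\varepsilon\,U(x+J).
\end{align*}
If there is no such jump, then $\xi_{\mathbf e}$ is the value at time $\mathbf e$ of a subordinator with bounded jumps. That variable has a finite exponential moment of some order $\theta>0$. Hence
$$\mu(]x,x+1])\leq\varepsilon\,U(x+J)+O(e^{-\theta x}),$$
and we conclude by \eqref{eq:subexp}.
\end{proof}

Next we express $a$ in terms of $U$. We recall the following facts from \cite{BY,BYsurvey}. The variable $R$ is positive and satisfies $a(t)=\er(e^{-tR})$. If $R$ and $I$ are taken independent, then $RI$ is exponential with parameter $1$. Moreover,
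\begin{equation}\label{eq:moments}
\er(R^s)=\phi(\alpha s)\,\er(R^{s-1})<\infty,\qquad s>0.
\end{equation}

\begin{lemma}\label{lemma:kernel}
Let $v(x)=e^{\alpha x}a(e^{\alpha x})$, $x\in\re$. Then $v=U*\kappa$, where
$$\kappa(z)=\er\left(Re^{\alpha z}\exp\{-Re^{\alpha z}\}\right).$$
The function $\kappa$ is positive and continuous, has integral $1/\alpha$, and satisfies $\kappa(z)\leq Ce^{-\alpha|z|/2}$ for some constant $C$.
\end{lemma}

\begin{proof}
We have $\int e^{-\lambda y}U(\dd y)=1/\phi(\lambda)$. So \eqref{eq:moments} says that the identity
$$\er\left(w(R)/R\right)=\int U(\dd y)\,\er\left(w(Re^{-\alpha y})\right)$$
holds for $w(r)=r^s$, $s>0$. By uniqueness of Mellin transforms, it holds for all measurable $w\geq0$. The choice $w(r)=tre^{-tr}$, with $t=e^{\alpha x}$, gives $v=U*\kappa$. The bound on $\kappa$ follows from $re^{-r}\leq\min\{r,r^{-1/2}\}$ and the finiteness of $\er(R)$ and $\er(R^{-1/2})$. The other properties are immediate.
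\end{proof}

We will also use a form of Potter's bound. Let $w\geq0$ be bounded and measurable on $\re$, eventually positive, and such that $w(x+y)/w(x)\to1$ as $x\to\infty$ for each $y$. Then there is a constant $C$ such that
\begin{equation}\label{eq:potter}
w(x+y)\leq Ce^{\alpha|y|/4}\,w(x)\qquad\text{for all large $x$ and all }y\in\re.
\end{equation}
Indeed, by Theorem 1.5.6 in \cite{BGT}, applied to $w\circ\log$, there is an $x_0$ such that this holds whenever $x\geq x_0$ and $x+y\geq x_0$. If $x+y<x_0\leq x$, then $w(x+y)$ is at most a constant times $w(x_0)$, and $x-x_0\leq|y|$.

\begin{proof}[Proof of Theorem \ref{th:2}]
\emph{(ii) implies (iv).} The measures $U(x+\dd y)/u(x)$ converge vaguely to Lebesgue measure, and $u$ satisfies \eqref{eq:potter}. By Lemma \ref{lemma:kernel}, the contribution of $\{|y|>L\}$ to
$$\frac{v(x)}{u(x)}=\int\kappa(-y)\,\frac{U(x+\dd y)}{u(x)}$$
is $O(e^{-\alpha L/4})$, uniformly for large $x$. Hence $v(x)\sim u(x)/\alpha$. This is the announced equivalent of $a$, and it shows that $a$ is regularly varying.

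\emph{(iv) implies (i').} Let $-\rho$ be the index of $a$, so that $v(x+y)/v(x)\to e^{\alpha(1-\rho)y}$. By Lemma \ref{lemma:kernel}, $v$ is bounded, because $u$ is bounded. Also $\int_0^\infty v(x)\dd x=\infty$, because $U$ has infinite mass. These two facts force $\rho=1$. Thus $v(x+y)/v(x)\to1$, and $v$ satisfies \eqref{eq:potter}.

By \eqref{eq:embed} we have $v\geq\mu*v$. Fatou's lemma then gives, for every $K$,
$$\limsup_{x\to\infty}\frac1{v(x)}\int_{]K,\infty[}v(x-z)\,\mu(\dd z)\leq\mu(]K,\infty[).$$
Since $v$ is bounded away from zero on $[-2,0]$, it follows that $\mu(]x,x+2])=o(v(x))$. By \eqref{eq:muPi},
\begin{equation}\label{eq:Piv}
\Pi(]x,x+1])=o(v(x)).
\end{equation}
On the other hand, $\kappa$ is bounded away from zero on $[-1,0]$, so $u\leq C_1v$ for some constant $C_1$. For an integer $A\geq1$ and large $x$, Lemma \ref{lemma:kernel} and \eqref{eq:potter} give
\begin{align*}
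v(x)&\leq C_2\,U(]x-A,x+A])+C_2\sum_{|n|\geq A}e^{-\alpha|n|/2}u(x+n)\\
&\leq C_2\,U(]x-A,x+A])+C_3\,e^{-\alpha A/4}v(x),
\end{align*}
with constants that do not depend on $A$. For $A$ large enough we get $v(x)\leq2C_2U(]x-A,x+A])$. Together with \eqref{eq:Piv}, this proves (i').

\emph{(iii) is equivalent to (iv).} By scaling, $\e_y(X(s)^{-\alpha})=y^{-\alpha}a(sy^{-\alpha})$. So the Markov property at time $t$ gives
\begin{equation}\label{eq:markov}
\frac{a((1+\lambda)t)}{a(t)}=\int a(\lambda z)\,\nu_t(\dd z)=\int\er(e^{-\lambda zR})\,\nu_t(\dd z),\qquad\lambda>0.
\end{equation}
The function $a$ is positive, bounded and continuous on $[0,\infty[$. If (iii) holds, the left-hand side of \eqref{eq:markov} therefore has a positive limit for each $\lambda$, and $a$ is regularly varying.

Conversely, assume (iv). We have seen that the index is $-1$, so \eqref{eq:markov} tends to $1/(1+\lambda)$. Thus, if $W_t$ has law $\nu_t$ and is independent of $R$, the product $W_tR$ converges in law to an exponential variable. For real $\theta$, it follows that
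$$\er(W_t^{i\theta})\,\er(R^{i\theta})\xrightarrow[t\to\infty]{}\Gamma(1+i\theta)=\er(I^{i\theta})\,\er(R^{i\theta}).$$
The gamma function has no zeros, so we may cancel $\er(R^{i\theta})$. Hence $\log W_t$ converges in law to $\log I$. This proves (iii) and identifies the limit.

\emph{Proof of \eqref{eq:entrance}.} Put $s=tx^{-\alpha}$. By scaling and the definition of $\nu_s$,
$$\e_x\left(f(X(t))\right)=\e_1\left(f(xX(s))\right)=s\,a(s)\int\frac1z\,f\left((t/z)^{1/\alpha}\right)\nu_s(\dd z).$$
The integrand is bounded and continuous on $]0,\infty[$, because it vanishes for small $z$. So the integral tends to $\er\left(I^{-1}f((t/I)^{1/\alpha})\right)$ as $x\to0+$. Finally, by (ii),
$$s\,a(s)\sim\alpha^{-1}u\left(\log(1/x)+\alpha^{-1}\log t\right)\sim\alpha^{-1}u(\log(1/x)).\qedhere$$
\end{proof}

\section{Proof of Theorem \ref{th:3}}\label{sect:th3}

We have $G(x)\geq\mu^{*n}(y)G(x-y)$ for all $n$, $x$ and $y$. By irreducibility, $G$ is positive, and for each $y$ the ratio $G(x-y)/G(x)$ stays between two positive constants. So every sequence $x_n\to\infty$ has a subsequence along which these ratios converge pointwise to a positive function $H$, with $H(0)=1$.

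Suppose that $\mu(x)/G(x)\to0$, and let $\delta\in\,]0,1[$. Apply Proposition \ref{prop:1} in setting (D), where $g=G$. It shows that, for every sufficiently large finite set $F\subset\Gamma$,
$$\sum_{z\notin F}\mu(z)G(x-z)\leq\delta\,G(x)\qquad\text{for all }x\in\Gamma.$$
Now $G(x)=\sum_z\mu(z)G(x-z)$ for $x\neq0$. Taking $x=x_n-y$ and passing to the limit, we obtain
$$(1-\delta)H(y)\leq\sum_{z\in F}\mu(z)H(y+z)\leq H(y).$$
Letting $F$ increase to $\Gamma$ and then $\delta\to0$ shows that $H$ is harmonic.

Conversely, suppose that $\mu(x_n)\geq\varepsilon G(x_n)$ along a sequence $x_n\to\infty$, for some $\varepsilon>0$. Let $H$ be a subsequential limit as above. For $F$ finite and $n$ large,
$$\sum_{z\in F}\mu(z)\frac{G(x_n-z)}{G(x_n)}\leq1-\frac{\mu(x_n)G(0)}{G(x_n)}\leq1-\varepsilon.$$
Hence $\sum_z\mu(z)H(z)\leq1-\varepsilon<H(0)$, and $H$ is not harmonic.

Finally, let $\mu$ be a symmetric probability, or a centred probability on $\ze^d$. By strict convexity, the only exponential $\chi$ with $\sum_z\mu(z)\chi(z)=1$ is $\chi=1$. By Deny's theorem, the positive harmonic functions are the constants. So all points of the Martin boundary are harmonic if and only if they all equal $1$, which is \eqref{eq:onepoint}. \qed

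\begin{proof}[Proof of Corollary \ref{cor:Zd}]
Replacing $\mu$ by $\tilde\mu=(\delta_0+\mu)/2$ multiplies $G$ by $2$ and makes the walk strongly aperiodic. By the local central limit theorem (P7.9 in \cite{spitzer}), there is a constant $c_1>0$ such that $\tilde\mu^{*n}(x)\geq c_1|x|^{-d}$ when $|x|$ is large and $|x|^2\leq n\leq2|x|^2$. Summing over these $n$ gives $\liminf_{x\to\infty}|x|^{d-2}G(x)>0$, and Theorem \ref{th:3} applies. Finite variance implies $\mu(x)=o(|x|^{-2})$, which gives the last assertion.
\end{proof}

\section{On the one-jump condition}\label{sect:examples}

Every lower bound on $U$ yields a sufficient condition in terms of $\Pi$ alone. We record two of them.

\begin{prop}\label{prop:2}
The assertions of Theorem \ref{th:2} hold in each of the following cases.
\begin{itemize}
\item[(a)] There is a constant $C$ such that, for every integer $n\geq1$,
$$\Pi(]x,x+1])\leq C\,\Pi(]x-n,x-n+1])\qquad\text{for all sufficiently large }x.$$
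\item[(b)] The tail $\Pib$ is regularly varying at infinity with index $-\beta$, where $0<\beta<1$, and
\begin{equation}\label{eq:rv}
x\,\Pib(x)\,\Pi(]x,x+1])\xrightarrow[x\to\infty]{}0.
\end{equation}
\end{itemize}
\end{prop}

\begin{proof}
Let $\mu$ be as in Section \ref{sect:th2}. In case (a), fix an integer $L\geq1$. By \eqref{eq:embed} and \eqref{eq:muPi}, for large $x$,
$$U(]x,x+3])\geq\sum_{n=1}^LU([n,n+1[)\,\mu(]x-n,x-n+2])\geq\frac{c_0}C\,U([1,L+1[)\,\Pi(]x,x+1]).$$
Since $U$ has infinite mass and $L$ is arbitrary, (i') holds.

In case (b), the tail of $\mu$ is equivalent to $\Pib$, by Karamata's Tauberian theorem. Theorems 1 and 2 of Erickson \cite{erickson} then give $\liminf_{x\to\infty}x\Pib(x)u(x)>0$. So \eqref{eq:rv} implies (i).
\end{proof}

Case (a) covers every L\'evy measure with an eventually decreasing density. It also covers every $\Pi$ such that $\Pi(]x+1,x+2])\sim\Pi(]x,x+1])$, which is the analogue of the condition in \cite{GOR}. In case (b), \eqref{eq:rv} is automatic when $\beta>1/2$. For smaller $\beta$ some condition is needed, as the next example shows. It is of the same type as the counterexamples to the strong renewal theorem in \cite{williamson}.

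\begin{example}
Let $0<\beta<1/2$, and let $\Pi_0$ be the L\'evy measure of a $\beta$-stable subordinator. Consider the driftless subordinator with L\'evy measure
$$\Pi=\Pi_0+\sum_{n\geq1}x_n^{-1/2}\delta_{x_n},\qquad x_1\geq1,\quad x_{n+1}\geq4x_n.$$
The atoms contribute at most $2x^{-1/2}$ to $\Pib(x)$. So $\phi$ is regularly varying at $0$ with index $\beta$, and Theorem 1 of \cite{CR} applies.

Let $U_n$ be the potential measure of the subordinator obtained by keeping only the atoms $x_1,\ldots,x_{n-1}$. The stable density at time $s$ and position $y$ is at most a constant times $\min\{s^{-1/\beta},sy^{-1-\beta}\}$. For $s\leq x^\beta$, the remaining compound Poisson part exceeds $x/2$ with probability exponentially small in $x$. Splitting the time integral at $s=x^\beta$, we obtain, for fixed $n$,
$$U_n(]x-\tfrac12,x+\tfrac12])=O(x^{\beta-1})=o(x^{-1/2}),\qquad x\to\infty.$$
We can therefore choose the $x_n$ inductively so that $U_n(J_n)\leq x_n^{-1/2}$, where $J_n=\,]x_n-\frac12,x_n+\frac12]$. A path that lies in $J_n$ has made no jump of size $x_j$ with $j>n$. Distinguishing whether or not it has made a jump of size $x_n$, and using the compensation formula, we get
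$$U(J_n)\leq U_n(J_n)+x_n^{-1/2}\,(U*U)([0,\tfrac12])\leq\left(1+U([0,\tfrac12])^2\right)\Pi(J_n).$$
So (i) fails. For this process $\log X(t)/\log t$ converges in law, but $\nu_t$ does not converge.
\end{example}

\section{Final comments}\label{sect:final}

Theorem \ref{th:1} and the strong renewal theorem answer different questions. When $\Pib$ is regularly varying with index $-\beta$, $0<\beta<1$, the strong renewal theorem is the statement
$$U(]x,x+h])\sim\frac h{\Gamma(\beta)\,x\,\phi(1/x)},\qquad h>0.$$
When it holds, it makes the normalisation in \eqref{eq:entrance} explicit. Condition \eqref{eq:rv} is necessary for it, but the full criterion of Caravenna and Doney \cite{CD} is an integral condition that controls $\Pi$ on a whole neighbourhood of $x$. By Proposition \ref{prop:2}, condition \eqref{eq:rv} alone is enough for the ratio theorem, and hence for the convergence of the renormalised laws of $X$. Our results do not give the order of magnitude of $u$ when the strong renewal theorem fails. Nor do they treat self-similar processes with non-monotone paths, or the random empirical measure of a fragmentation, as opposed to its mean.

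We end with the question raised in Remark 1 of \cite{CR}. It is shown there that $\log X(t)/\log t\to1/\alpha$ almost surely when $m<\infty$, and it is asked whether a finite mean is necessary. It is, as a short consequence of a theorem of Kesten \cite{kesten}. That theorem states that independent, identically distributed positive variables $\Delta_n$ with infinite mean satisfy
$$\limsup_{n\to\infty}\frac{\Delta_n}{\Delta_1+\cdots+\Delta_{n-1}}=\infty\qquad\text{a.s.}$$
Suppose that $m=\infty$. Let $T_n$ and $\Delta_n$ be the time and the size of the $n$-th jump of $\xi$ larger than $1$, and put $t_n=\int_0^{T_n}e^{\alpha\xi_s}\dd s$. Then $t_n\to\infty$ and, under $\p_1$, we have $\log X(t_n)\geq\Delta_n$. By the law of large numbers, both $T_n$ and the contribution of the drift and the small jumps to $\xi_{T_n}$ are $O(n)$ almost surely. Hence
$$\log t_n\leq\log T_n+\alpha\xi_{T_n-}=O(\Delta_1+\cdots+\Delta_{n-1})\qquad\text{a.s.}$$
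It follows that $\limsup_{t\to\infty}\log X(t)/\log t=\infty$ almost surely, for every subordinator with infinite mean.

\end{document}
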